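\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}

\title{Critical exponents for typical periodic planar lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random $N$-periodic subgraph of the triangular lattice, of density larger than $1/2$. We show that, with probability tending to one as $N\to\infty$, site percolation on this graph obeys Cardy's formula up to a linear map and has the critical exponents $5/48$, $5/4$, $5/36$, $43/18$ and $4/3$. These graphs are not self-matching and their thresholds are not known. The result follows from a criterion that applies to periodic planar models with no symmetry or duality: a critical model whose connection probabilities at one scale are close enough to those of the triangular lattice belongs to its universality class.
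\end{abstract}

{\bf MSC class.:} 60K35, 82B27, 82B28, 82B43

\section{Introduction}

The purpose of this paper is to determine the critical exponents of percolation on a large class of planar lattices for which no exact solution is available.

Colour each vertex of a periodic planar graph blue with probability $p$ and yellow otherwise, and let $\theta(p)$ be the density of the infinite blue cluster. For the triangular lattice $\T$, Smirnov and Werner \cite{SW} deduced from \cite{S,LSW1,LSW2,K} that $\theta(p)=(p-p_c)^{5/36+o(1)}$, along with the other classical exponents. The same numbers are expected on every periodic planar graph, and the first question at the end of \cite{SW} asks for other lattices. Cardy's formula has recently been obtained for the two candidates named there, bond percolation on $\Z^2$ \cite{O1} and Voronoi percolation \cite{O2}. Both have an exact duality between the colours. The other universality results that we know of also rest on exact identities, such as the star-triangle relation \cite{GM,HM}, or colour switching and explicit local maps to $\T$ \cite{CNS,CL,MW}. No such identity is available on a general periodic graph.

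Here is an instance of what we prove. Delete each vertex of an $N\times N$ rhombus of $\T$ with probability $1/3$, and repeat the pattern periodically. If $N$ is large then, with high probability, site percolation on the resulting graph has the exponents of \cite{SW}. The order of limits matters: the graph is fixed before the scale tends to infinity and before $p$ tends to its threshold. Averaging over the deleted set only gives information at scales comparable to $N$. The main work is to pass from one scale to all larger scales, and it has three parts.

\begin{itemize}
\item An arbitrary local modification of critical percolation is felt at distance $R$ only through three real numbers, up to an error $R^{-11/5}$. One of them comes with the factor $R^{-5/4}$ and acts as a shift of $p$. The other two come with $R^{-2}$ and act as a linear distortion of the plane (Section~\ref{s:exp}).

\item Two models that are close at one scale can be coupled so that one is turned into the other square by square, each step being very unlikely to alter any long connection (Section~\ref{s:coup}).

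\item Since $11/5>2$, the discrepancy between the two models contracts from one scale to the next, except in three directions. A degree argument cancels these three directions by a suitable choice of a sheared near-critical triangular lattice as the second model (Section~\ref{s:ren}).
\end{itemize}

This is the renormalization picture of the physics literature. A rigorous version for percolation was envisaged by Langlands and Lafortune \cite{LL}. Comparing models by successive local changes goes back to Benjamini and Schramm \cite{BS} and to Beffara \cite{Be}, who saw that a cancellation in the four-arm event is needed. We use the scaling limits of \cite{CN,SS,GPS1,GPS2}, Cardy's link between several SLE curves and Dyson's Brownian motion \cite{Ca} (see also \cite{Z}), and noise sensitivity \cite{BKS}. The results of \cite{O1,O2} are not used.

We do not prove the full universality conjecture. For a given lattice, such as $\Z^2$ with site percolation, our criterion reduces it to an estimate at a single scale, but the constants are not explicit.

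\section{Exponents and a finite-size criterion}\label{s:main}

Let $(h_v)_{v\in\T}$ be $N\T$-periodic weights, independent within a period, with a fixed law on $[0,1]$ of mean $\bar h>1/2$. Given the weights, $\Prob_p$ colours $v$ blue with probability $ph_v$, independently for all $v\in\T$. Weights in $\{0,1\}$ give ordinary site percolation on a periodic subgraph. Let $p_c$ be the threshold, let $C_o$ be the cluster of a vertex $o$ chosen uniformly in a period, and put
$$
\theta(p)=\Prob_p[|C_o|=\infty],\qquad
\chi(p)=\E_p\big[|C_o|;|C_o|<\infty\big],\qquad
\xi(p)^2=\frac{\E_p\big[\sum_{v\in C_o}|v-o|^2;|C_o|<\infty\big]}{\chi(p)}.
$$
Write $\pi_1(R)$ and $\pi_4(R)$ for the probabilities at $p_c$ of one blue arm, and of four alternating arms, from a fixed large box to distance $R$. A quad is a Jordan domain with two marked disjoint boundary arcs.

\begin{theorem}[Typical lattices]\label{t:main}
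With probability tending to one as $N\to\infty$, the weights are such that $0<p_c<1$ and the following statements hold.
\begin{itemize}
\item[(i)] There is an invertible linear map $L$ such that, for every quad $Q$, the $\Prob_{p_c}$-probability of a blue crossing of $\ell Q$ converges as $\ell\to\infty$ to Cardy's formula for $L^{-1}Q$.
\item[(ii)] As $R\to\infty$, $\pi_1(R)=R^{-5/48+o(1)}$ and $\pi_4(R)=R^{-5/4+o(1)}$.
\item[(iii)] As $p\downarrow p_c$, $\theta(p)=(p-p_c)^{5/36+o(1)}$.
\item[(iv)] As $p\to p_c$, $\chi(p)=|p-p_c|^{-43/18+o(1)}$ and $\xi(p)=|p-p_c|^{-4/3+o(1)}$.
\end{itemize}
\end{theorem}

\paragraph{Models.}
We write $\Lambda_r(x)=x+[-r,r]^2$, and outside Section~\ref{s:exp} we measure distances in the sup norm. The \emph{unit squares} are the $\Lambda_{1/2}(x)$, $x\in\Z^2$. A \emph{model} is a locally finite tiling of the plane by closed convex polygons, called cells, which are blue independently, each with its own probability. The union of the blue cells is denoted by $\omega$, and its complement is yellow. For example, site percolation on $\Z^2$ is given by the tiling by octagons and squares, the squares being always yellow.

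A \emph{connection event} is the event that $E$ and $F$ are joined by a path in $(\omega\cap D)\cup B$. Here $B,D,E,F$ are finite unions of closed axis-parallel rectangles with rational corners, and $E,F$ are connected and disjoint.

\paragraph{The triangular lattice.}
For $L\in GL_2(\R)$ and $\lambda\in\R$, colour the hexagons of $\delta L\T$ blue with probability $1/2+\lambda\delta^2/\pi_4^{\T}(1/\delta)$. We call $\lambda$ the \emph{bias}. We use the following known facts.

\begin{itemize}
\item[(F1)] \emph{Arm estimates} \cite{SW,LSW2,K,N}. The probabilities of one arm, four alternating arms and six alternating arms from radius $r$ to radius $R$ are at most $C(r/R)^{\gamma}$, with $\gamma=0.1$, $1.24$ and $2.9$. For three alternating arms in a half-plane, $\gamma=2$. The four-arm probability is quasi-multiplicative, with exponent $5/4$. In bounded regions this remains true for bounded biases, which may vary from site to site.

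\item[(F2)] \emph{Scaling limit} \cite{CN,GPS1,GPS2}. As $\delta\to0$, the joint law of finitely many connection events converges, locally uniformly in $(L,\lambda)$, to a law $\mu_{L,\lambda}$ that is continuous in $(L,\lambda)$. One has $\mu_{L,\lambda}(\ell\cC)=\mu_{L,\lambda\ell^{3/4}}(\cC)$. The crossing probability of a quad is continuous in the quad, increases strictly from $0$ to $1$ with $\lambda$, and for $\lambda=0$ is Cardy's formula for $L^{-1}Q$.

\item[(F3)] \emph{Factorization} \cite{SS}. Up to an arbitrarily small $\mu_{L,\lambda}$-probability, a connection event is a Boolean function of finitely many connection events, each located in the interior of a single unit square within distance $1$ of $D$.

\item[(F4)] \emph{Conformal invariance} \cite{S,CN,KS,LSW1}. Let $L$ be the identity and $\lambda=0$. In discrete domains converging in the Carath\'eodory sense, the exploration path converges to $SLE_6$, chordal or radial. Thus $j\le3$ alternating crossings of a discrete quad conformally equivalent to a half-annulus of radii $r<R$ have asymptotic probability at most $C(r/R)^{j(j+1)/6}$. By locality, connection probabilities in smooth doubly connected domains also have conformally invariant limits (see \cite{Du}).
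\end{itemize}
The sources state (F2) and (F3) for crossings of quads. For the passage to other connection events, see \cite[Section 2]{GPS1} and \cite{CCK}.

Let $\cE$ be a finite family of connection events. A model is \emph{$(\cE,\eps)$-close} to $\mu_{L,\lambda}$ if its cells have diameter less than $\eps$ and the joint law of the events of $\cE$ is at total variation distance less than $\eps$ from $\mu_{L,\lambda}$.

\begin{theorem}[Finite-size criterion]\label{t:crit}
For every $L_0$ there are a finite family $\cE$ and constants $\eps_*,c,n_0>0$ such that every $\Z^2$-periodic model that is $(\cE,\eps_*)$-close to $\mu_{L_0,0}$ has one of the following properties.
\begin{itemize}
\item[(a)] There is $L$ such that, for every quad $Q$, the crossing probability of $\ell Q$ tends to $\mu_{L,0}(Q)$ as $\ell\to\infty$. The same holds for crossings of square annuli, and of squares in which a central square has been made blue or yellow.
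\item[(b)] There is $n_*\in[n_0,\infty)$ such that, for $n_0\le n\le n_*$, each colour crosses each horizontal or vertical $n\times3n$ rectangle the long way with probability at least $c$. Moreover, for one of the colours, an arm from $\Lambda_{n_*}(x)$ to $\partial\Lambda_{jn_*}(x)$ has probability at most $e^{-cj}$ for all $x$ and $j\ge2$.
\end{itemize}
\end{theorem}

We first explain how Theorem~\ref{t:main} follows from Theorem~\ref{t:crit} and from the next fact, which is proved in Section~\ref{s:typ}. Let $L_0$ map $\T$ onto $\Z^2$, and draw the model of Theorem~\ref{t:main} on $N^{-1}L_0\T$, so that it is $\Z^2$-periodic.

\begin{proposition}\label{p:typ}
For all $\cE$ and $\eps$, with probability tending to one as $N\to\infty$, $p_c$ lies in $(0,1)$ and $\Prob_p$ is $(\cE,\eps)$-close to $\mu_{L_0,0}$ for all $p$ in a neighbourhood of $p_c$.
\end{proposition}

\paragraph{Kesten's scaling relations.}
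Exponential decay for either colour persists under a small change of $p$. Hence (a) holds at $p_c$, which is (i). Alternative (a) is impossible for $p>p_c$, because it gives yellow circuits at all scales, and for $p<p_c$ by sharpness \cite{AB}. So (b) holds for $p\ne p_c$ near $p_c$, with some $n_*=n_*(p)$.

At $p_c$ we have box-crossing estimates for both colours, and hence separation of arms and quasi-multiplicativity \cite{K,N}. In particular, the four-arm probability of an annulus is comparable to the probability that its hole is pivotal for the crossing of the outer square. By (a), this probability and the one-arm probability have the same scaling limits as on $L\T$. Multiplying over annuli of a large fixed ratio, as in \cite{SW}, gives (ii).

Kesten's proof of the scaling relations \cite{K,N} uses the symmetries of the lattice only to obtain the two properties listed in (b). It therefore gives
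$$
|p-p_c|\,n_*^2\,\pi_4(n_*)\asymp1,\qquad
\chi(p)\asymp n_*^2\,\pi_1(n_*)^2,\qquad
\xi(p)\asymp n_*,
$$
and $\theta(p)\asymp\pi_1(n_*)$ for $p>p_c$. Vanishing weights cause no trouble in Russo's formula. If a box of fixed large size is pivotal, then either closing its sites or opening a circuit around it changes the outcome, and doing so one site at a time produces a pivotal site of positive weight. Now (iii) and (iv) follow from (ii).

\begin{rem}
The same deduction applies to site percolation on $\Z^2$. If its connection probabilities at $p_c$ approach those of the triangular lattice along a single sequence of scales, then all of (i)--(iv) hold for it.
\end{rem}

\section{Expansion of the four-arm event}\label{s:exp}

In this section we consider critical percolation on $\delta\T$, and $B_r$ is the Euclidean disc of radius $r$. A \emph{wiring} $\zeta$ is a colouring of the hexagons that meet $B_1$, together with an arbitrary equivalence relation on the blue ones. The relation replaces adjacency among these hexagons, and need not be planar. An \emph{$R$-observable} is a $[0,1]$-valued function of the colours of the hexagons not contained in $B_R$ and of the blue connections between them.

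Let $X$ be the set of angles $\vt_1<\vt_2<\vt_3<\vt_4<\vt_1+2\pi$, where $\vt$ is identified with $(\vt_3,\vt_4,\vt_1+2\pi,\vt_2+2\pi)$. The arcs $(\vt_1,\vt_2)$ and $(\vt_3,\vt_4)$ are blue. Define on $X$
$$
\psi(\vt)=\prod_{i<j}\Big(\sin\frac{\vt_j-\vt_i}2\Big)^{1/3},\qquad
\phi(\vt)=e^{-i(\vt_1+\vt_2+\vt_3+\vt_4)/2}.
$$
For a quad $Q$ containing $0$, let $f$ map $Q$ conformally onto $B_1$, with $f(0)=0$ and $f'(0)=1/\rho>0$. Let $\vt$ be the image of the four marked points, and put
$$
\beta(Q)=\big(\rho^{-5/4}\psi(\vt),\ \rho^{-2}\psi(\vt)\phi(\vt)\big)\in\R\times\C .
$$
We pair elements of $\R\times\C$ by $\langle(m,w),(\beta_0,\beta_1)\rangle=m\beta_0+\Re(w\beta_1)$.

\begin{theorem}[Expansion]\label{t:exp}
There are a constant $C$ and, for each $\delta$, a function $\alpha$ from wirings to $\R\times\C$, with $|\alpha|\le C$ and the following property. If $R\ge C$ and $\delta\le\delta(R)$, then every $R$-observable $F$ has coefficients $\beta(F)$, with $|\beta_0|\le CR^{-5/4}$ and $|\beta_1|\le CR^{-2}$, such that for all $\zeta,\zeta'$
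$$
\big|\,\E[F\mid\zeta]-\E[F\mid\zeta']-\langle\alpha(\zeta)-\alpha(\zeta'),\beta(F)\rangle\big|\le CR^{-11/5}.
$$
If $F$ is the crossing of a polygonal quad $Q\supset B_R$ and $\delta\le\delta(Q)$, one may take $\beta(F)=\beta(Q)$.
\end{theorem}

We reduce this to a special case. Let $Q\setminus K$ be a doubly connected union of hexagons, with $B_1\subset K$, and with four arcs of alternating colours on each boundary component. Let $q(K,Q)$ be the probability that all four interfaces go from $\partial Q$ to $K$. Let $g(z)=z+O(1)$ map the complement of $K$ conformally onto $\{|z|>r\}$, and let $\vt'\in X$ be the image of the marked points of $K$. We will show that there are constants $\kappa_0,\kappa_1$ such that, for $\rho\ge Cr$,
\begin{equation}\label{e:q}
q(K,Q)=\langle\alpha(K),\beta(Q)\rangle+O\big((r/\rho)^{11/5}\big)+o(1),
\end{equation}
where $\alpha(K)=\big(\kappa_0r^{5/4}\psi(\vt'),\ \kappa_1r^2\psi(\vt')\overline{\phi(\vt')}\big)$. The term $o(1)$ tends to $0$ with $\delta$, uniformly over $Q$ contained in a given disc.

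\subsection{Reduction to four interfaces}

We use the exploration of flower domains, as in \cite{DM}. Reveal the hexagons that meet $B_2$. For $s=4,8,\dots$ in turn, follow all interfaces leaving this set until they return to it or reach $\partial B_s$. Stop at the first radius $S$ that is reached by at most four of them, and let $K$ be the complement of the unbounded unexplored component. The boundary of $K$ changes colour only at the tips of these interfaces. Let $\iota$ be the indicator that $K$ has four arcs and that its two blue arcs are connected inside $K$. Connections outside $K$ depend on $\zeta$ only through $\iota$.

Explore in the same way inwards from $\partial B_{R/2}$, with radii $R/4,R/8,\dots$ down to $1$. This gives a radius $S'$, with $S'=0$ if we never stop, and the unexplored component $Q$ of the origin. Then $F=F_0+F_1\,1_{\{Q\text{ is crossed}\}}$, where $F_0$ and $F_1$ are determined by this exploration and $|F_1|\le1$. We take $F_1=0$ unless $Q$ has four arcs. By the six-arm bound,
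$$
\Prob[S\ge s]\le Cs^{-2.9},\qquad \Prob[S'\le s']\le C(s'/R)^{2.9}\quad(s'\ge1).
$$

On $\{S'\ge CS\}$ the two explorations use disjoint hexagons, so we may compute as if they were independent. The complementary event has probability $O(R^{-2.9}\log R)$. Joining the blue arcs of $K$ creates a crossing of $Q$ exactly when the four interfaces go across. Hence, up to a term that does not depend on $\zeta$,
$$
\E[F\mid\zeta]=\E\big[\iota\,F_1\,q(K,Q);\,S'\ge CS\big]+O(R^{-2.8}).
$$
Define $\alpha(\zeta)=\E[\iota\,\alpha(K)]$ and $\beta(F)=\E[F_1\beta(Q)]$. Since $2.9>2$, they obey the stated bounds. Now insert (\ref{e:q}) and sum over dyadic values $s,s'$ of $S,S'$. The remainder in (\ref{e:q}) contributes at most
$$
C\sum_{s'\ge Cs}s^{-2.9}(s'/R)^{2.9}(s/s')^{2.2}\le CR^{-2.2}.
$$
Dropping the condition $S'\ge CS$ in the main term costs at most
$$
C\sum_{s'<Cs}s^{-2.9}(s'/R)^{2.9}(s/s')^{2}\le CR^{-2.9}\log R.
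$$
This proves Theorem~\ref{t:exp}. For its last assertion, omit the outer exploration. It remains to prove (\ref{e:q}).

\subsection{Conformal types}

Let $G_t(\vt,\vt')$ be the limit of $q$ for the round annulus $\{e^{-t}<|z|<1\}$ with marks $\vt$ and $\vt'$. Let $\Delta$ be the length of the shortest of the eight arcs, measured by angles.

\paragraph{Moving the boundary.}
Map $Q\setminus K$ conformally onto a round annulus, and use logarithmic coordinates there. Suppose that we give a collar of width $\eps\le\Delta/10$ the colour of the adjacent boundary, and move the marks by at most $\eps$. Do this one $\eps$-box at a time. A box at distance $j\eps$ from the nearest mark can change the way in which the interfaces pair the marks only if there are three alternating arms from distance $\eps$ to $j\eps$, and two from $j\eps$ to $\Delta$. By (F4), the pairing changes with asymptotic probability at most
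\begin{equation}\label{e:collar}
C\sum_{j\le C/\eps}j^{-2}\,\frac{j\eps}{\Delta}\le C\,\frac{\eps\log(1/\eps)}{\Delta}.
\end{equation}

Once the collars are removed, the domain is smooth and (F4) applies. Moreover $q$ is small when $\Delta$ is small, by the one-arm bound. Compactness in the Carath\'eodory topology now shows that $q(K,Q)$ is equal, up to the uniform $o(1)$ of (\ref{e:q}), to the value of $G$ at the conformal type of $Q\setminus K$.

The event defining $G_t$ also requires four arms in the middle of the annulus, which is independent of the neighbourhood of the boundary. Hence changing $(t,\vt,\vt')$ by $O(e^{-t})$ changes $G_t$ by at most
\begin{equation}\label{e:lip}
Ce^{-1.24t}\,te^{-t}/\Delta\le Ce^{-2.23t}/\Delta .
\end{equation}
If $\Del\!ta$ is $O(e^{-t})$, the four-arm bound alone gives this.

\paragraph{Comparison of coordinates.}
Let $H$ map $Q\setminus K$ onto $\{e^{-t}<|z|<1\}$, and let $\rho\ge Cr$. We claim that $t=\log(\rho/r)+O(r/\rho)$. We also claim that, for a suitable rotation of $H$, the angles given by $H$ differ by $O(r/\rho)$, in the $C^1$ norm, from those given by $f$ on $\partial Q$ and by $g$ on $\partial K$.

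By Koebe's estimates, $\log(\rho f(z)/z)=O(|z|/\rho)$ for $|z|\le\rho/8$, and $\log(g(z)/z)=O(r/|z|)$ for $|z|\ge8r$. The function $U=\log(zH/(fg))$ is single-valued. Its real part is $O(r/\rho)$ on $\partial Q$, and is $\log(\rho/r)-t+O(r/\rho)$ on $\partial K$. Its mean over $\{|H|=s\}$ does not depend on $s$. This gives the first claim, and shows that $\Re U=O(r/\rho)$ everywhere. Rotate $H$ so that the mean of $U$ is real. On $\{|H|>1/2\}$, the function $\log(H/f)$ has mean and real part $O(r/\rho)$, and its real part vanishes on $\{|H|=1\}$. By reflection, it is $O(r/\rho)$ on this circle, together with its derivative in the coordinate $H$. The inner boundary is treated in the same way.

This change of angles multiplies $\psi$ and $\phi$ by $1+O(r/\rho)$. So (\ref{e:q}) follows once we show that, uniformly on $X\times X$,
\begin{equation}\label{e:G}
G_t(\vt,\vt')=\psi(\vt)\psi(\vt')\Big(\kappa_0e^{-5t/4}+e^{-2t}\Re\big(\kappa_1\phi(\vt)\overline{\phi(\vt')}\big)\Big)+O(e^{-2.23t}).
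\end{equation}

\subsection{Four explorations in an annulus}

\paragraph{An approximate evolution equation.}
Explore the interfaces from the four outer marks in turn, each time until $\log\rho$ has decreased by a small fixed step. By (F4), during the $i$th exploration $\vt_i$ moves as $\sqrt6$ times a Brownian motion, and each other $\vt_j$ has velocity $\cot((\vt_j-\vt_i)/2)$. As the step tends to zero, the marks converge to the diffusion with generator
$$
\mathcal G=\frac34\sum_j\partial_j^2+\frac14\sum_j\sum_{i\ne j}\cot\Big(\frac{\vt_j-\vt_i}2\Big)\partial_j ,
$$
up to the time when some arc reaches a prescribed small length. At that time $q$ is small. Let $P_s$ be the semigroup of this diffusion, killed when two marks meet. The same semigroup describes the inner marks when $\log r$ grows by $s$.

The probability $q$ is a martingale for these explorations. Start from a round annulus of modulus $t+2s$, and explore for time $s$ from each side. The comparison of coordinates and (\ref{e:lip}) give, for large $t$ and locally uniformly in $s\ge3$,
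\begin{equation}\label{e:evol}
G_{t+2s}=(P_s\otimes P_s)\,G_t+O(e^{-2.23t}).
\end{equation}
Here we used that $(P_s\otimes P_s)(1/\Delta)$ is bounded, which we check next.

\paragraph{The spectrum.}
A direct computation gives $\mathcal G\psi=-\frac54\psi$ (see \cite{Ca}). Thus $P_s=e^{-5s/4}\psi\widetilde P_s\psi^{-1}$, where the generator of $\widetilde P$ is $\mathcal G$ with the coefficient $1/4$ replaced by $1/2$. This is Dyson's circular Brownian motion with parameter $4/3$. Its particles never meet, and it is reversible for the probability measure $\nu$ proportional to $\psi^4\,d\vt$.

The mean $\bar\vt$ of the four angles is a Brownian motion with generator $\frac3{16}\partial^2$, independent of the relative positions $\vt_j-\bar\vt$. On vectors $v$ of zero sum, the derivative of the drift is the quadratic form
$$
-\frac14\sum_{i<j}\frac{(v_i-v_j)^2}{\sin^2((\vt_i-\vt_j)/2)}\le-|v|^2 .
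$$
Two copies of the relative motion driven by the same noise therefore approach each other at rate at least $1$, and the relative motion has spectral gap at least $1$. The eigenfunctions on $X$ that depend only on $\bar\vt$ are $\phi^j=e^{-2ij\bar\vt}$, $j\in\Z$, with decay rates $3j^2/4$. So the only rates below $1$ are $0$ and $3/4$, with eigenfunctions $1,\phi,\bar\phi$.

Since the drift is monotone, a bounded additional drift forces two copies to meet by time $1/2$. Girsanov's theorem then gives $(\widetilde P_{1/2}F(\vt))^2\le C\widetilde P_{1/2}(F^2)(\vt')$ for all $\vt,\vt'$; this is Wang's Harnack inequality \cite{W}. Hence $\widetilde P_{1/2}$ maps $L^2(\nu)$ to $L^\infty$, and by symmetry $\widetilde P_1$ has a bounded density with respect to $\nu$. As $\psi^3$ is at most a constant times the shortest arc, the bound used in (\ref{e:evol}) follows. We also obtain, on bounded functions and for $s\ge3$,
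$$
P_s=e^{-5s/4}\,\Pi_0+e^{-2s}(\Pi_1+\Pi_{-1})+O(e^{-9s/4}),
$$
where $\Pi_j$ is a bounded projection onto $\psi\phi^j$ that commutes with $P_s$.

\paragraph{Conclusion.}
Let $\Pi=\Pi_{-1}+\Pi_0+\Pi_1$, and apply $(1-\Pi)\otimes1$ to (\ref{e:evol}), this time exploring for time $s$ from the outside and for time $3$ from the inside. The sup norm $y(t)$ of $((1-\Pi)\otimes1)G_t$ satisfies
$$
y(t+s+3)\le Ce^{-9s/4}y(t)+C(s)e^{-2.23t}.
$$
Fix $s$ with $Ce^{-9s/4}\le e^{-2.24(s+3)}$. Iterating gives $y(t)=O(e^{-2.23t})$. The same holds in the second variable.

It remains to consider $(\Pi\otimes\Pi)G_t$. By rotation invariance, it is a combination of the three functions $\psi\phi^j\otimes\psi\phi^{-j}$. By (\ref{e:evol}), their coefficients satisfy $c_j(t+2s)=e^{-2sx_j}c_j(t)+O(e^{-2.23t})$ for $s\in[3,6]$, with $x_0=5/4$ and $x_{\pm1}=2$. Hence $c_j(t)$ is a constant times $e^{-tx_j}$, up to $O(e^{-2.23t})$. This proves (\ref{e:G}), and with it Theorem~\ref{t:exp}.

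\section{Interpolating between two models}\label{s:coup}

Let $\omega$ and $\omega'$ be two models, which we call \emph{layers}. Placing them side by side would create a microscopic seam over which we have no control. Instead we let them overlap, and link their long paths.

A \emph{painting} declares each unit square free, blue or yellow. The painted layers are $(\omega\cap D)\cup B$ and $(\omega'\cap D)\cup B$, where $D$ and $B$ are the unions of the free and of the blue squares. From now on the layers are painted.

Divide the unit squares into closed \emph{pixels} of small side $b$. The distance between two pixels is that between their centres, and $\Lambda_r(c)$ is concentric with the pixel $c$. For $y\in\Z^2$, let the $t_y$ be independent and uniform in $[1,2]$. A \emph{gate} is a pixel that meets some $\partial\Lambda_{t_y}(y)$. Every path of diameter at least $5$ meets a gate. A blue point of a pixel $c$ \emph{reaches distance $r$} if it is connected, in its layer, to a pixel at distance at least $r$ from $c$. A \emph{port} is a point of a gate that reaches distance $20$.

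For $S\subset\Z^2$, the \emph{hybrid} $H(S)$ is the disjoint union of the part of $\omega$ within distance $200$ of $S$ and the part of $\omega'$ within distance $200$ of $\Z^2\setminus S$. In addition, a \emph{rung} connects any two ports of this union that lie in the same gate and in different layers.

Call $x\in\Z^2$ \emph{good} if, for every pixel $c\subset\Lambda_{400}(x)$:
\begin{itemize}
\item[(G1)] if $c$ is a gate then, in each layer, any two points of $c$ that reach distance $6$ are connected inside $\Lambda_6(c)$;
\item[(G2)] for each pixel $c'$ at distance at least $1$ from $c$, the pixels $c$ and $c'$ are connected inside $\Lambda_{70}(c)$ either in both layers or in neither.
\end{itemize}
A point with no free square within distance $500$ is always good. We need two facts.

\begin{lemma}\label{l:transfer}
If $x$ is good, then any path between points outside $\Lambda_{400}(x)$ in one of the hybrids $H(S\cup\{x\})$ and $H(S\setminus\{x\})$ can be changed, inside $\Lambda_{400}(x)$, into a path in the other.
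\end{lemma}

\begin{lemma}\label{l:coupling}
Given $L,\lambda$ and $\eta>0$, there are $b,\eps_0>0$ and a finite family $\cE_0$ of connection events in $\Lambda_{500}(0)$ with the following property. Suppose that both models are $(\cE_0+x,\eps_0)$-close to $\mu_{L,\lambda}$ for all $x\in\Z^2$. Then they can be coupled so that, for each painting, each $x$ is good with probability at least $1-\eta$. In this coupling the variables $X_y$, $y\in\Z^2$, are independent, where $X_y$ consists of $t_y$ and of the colours of the cells of both models that are centred in the unit square at $y$. The coupling is $\Z^2$-periodic if the models are.
\end{lemma}

Hybrids interpolate between connection events, in the following sense. Suppose that $B,D,E,F$ are unions of unit squares. Paint $B\cup E\cup F$ blue, leave the rest of $D$ free, and paint everything else yellow. Suppose that there are points $e\in E$ and $f\in F$ at distance more than $400$ from $S$ and from all squares that are not blue. If $S=\emptyset$, then $\{e\leftrightarrow f\text{ in }H(S)\}$ is the connection event for $\omega'$. If $S$ contains all points within distance $500$ of the free squares, then it is the connection event for $\omega$. Indeed, the layer $\omega'$ is then present only in painted squares, and a path can change layers at any gate of the overlap.

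\subsection{Transferring paths}

We prove Lemma~\ref{l:transfer}. Suppose that ports in the gates $c_1$ and $c_2$ are joined, in one layer, by a path of diameter at most $45$ that meets $\Lambda_{201}(x)$. We claim that, in either layer, both gates contain ports and all these ports are connected inside $\Lambda_{100}(c_1)$.

The ports exist by (G2). In the layer of the path, the claim follows from (G1). Consider the other layer. If $c_1$ and $c_2$ are at distance at least $6$, then (G2) provides a path between them. Its ends reach distance $6$, so (G1) applies. If they are closer, follow the arm of the port in $c_1$ to a gate $c_3$ at distance between $13$ and $20$ from $c_1$. Then (G2) connects $c_3$ to each of $c_1$ and $c_2$, and we apply (G1) in the three gates.

Now take a path in one hybrid and cut it at its rungs. On a segment of diameter more than $45$, every point in a gate is a port. We can therefore cut the part of the path near $x$ into pieces of diameter at most $45$, each lying in one layer and joining two ports. In any hybrid, one of the layers is present on the whole of $\Lambda_{100}(c_1)$. Replace each piece that meets $\Lambda_{201}(x)$ by a path in such a layer of the second hybrid. The other pieces are present in both hybrids. Consecutive pieces end at ports of the same gate, so they are connected by a rung or by (G1). This proves the lemma.

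\subsection{The coupling}

We prove Lemma~\ref{l:coupling}. Only finitely many local paintings are relevant to a given $x$. We first choose $b$, and then $\cE_0$ and $\eps_0\ll b$. We may thus assume box-crossing estimates for both colours in each unpainted layer, at all scales between $b$ and $10$, with constants independent of $b$.

\paragraph{The condition (G1).}
This is a variant of Garban's four-arm estimate \cite[Appendix B]{SS}, in the form given by van den Berg and Nolin \cite{BN}. Fix a layer and a point $y$. Let $Z$ be the number of blue clusters in $\Lambda_3(y)$ that join $\partial\Lambda_3(y)$ to $\Lambda_{5/2}(y)$. It is a decreasing function of the cells in $\Lambda_{2.2}(y)$. Distinct clusters that contain no painted blue point cross $\Lambda_{2.9}(y)\setminus\Lambda_{2.7}(y)$ through disjoint sets of cells. So $\E[Z^2]\le C$ by the BK inequality.

Let $c\subset\Lambda_{2.1}(y)$ be a free pixel at distance more than $\sqrt b$ from the sides of the unit squares. Let $A_c$ be the event that two of the $Z$ clusters meet $c$; it occurs whenever (G1) fails at $c$. Let $O_c$ be the event that a blue circuit surrounds $c$ in $\Lambda_{2b}(c)$, and put $W_c=1_{O_c}-\Prob[O_c]$. Couple the configuration monotonically with one conditioned on $O_c$, changing only cells that meet $\Lambda_{2b}(c)$. This cannot increase $Z$, and it decreases $Z$ on $A_c$. As $\Prob[O_c]$ is bounded below,
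$$
\Prob[A_c]\le-C\,\E[ZW_c].
$$

Split these pixels into boundedly many classes, so that within a class the boxes $\Lambda_{2b}(c)$ meet disjoint sets of cells. Fix a class, and reveal all cells that meet none of its boxes. Then reveal, one after the other, the boxes that are found to be connected to $\partial\Lambda_3(y)$. This determines $Z$. Let $Y_c$ indicate that the box of $c$ is revealed. Then $\E[ZW_c]=\E[ZY_cW_c]$, and the variables $Y_cW_c$ are orthogonal. Also $\E[Y_c]\le Cb^{2\gamma}$ for some $\gamma>0$, because an arm of length $\sqrt b/2$ is needed. By the Cauchy--Schwarz inequality,
$$
\sum_c\Prob[A_c]\le Cb^{\gamma-1}.
$$
A given pixel meets $\partial\Lambda_{t_y}(y)$ with probability at most $b$. So (G1) fails at one of these gates with probability $O(b^\gamma)$.

Consider now the gates of $\partial\Lambda_{t_y}(y)$ within $\sqrt b$ of a side of a unit square. Unless $|t_y-3/2|\le b^{1/4}$, they lie in boundedly many boxes of radius $2\sqrt b$, whose centres are at distance at least $b^{1/4}$ from all corners of unit squares. With high probability, the unpainted layer has no blue arm of length $b^{1/4}/2$ from any of these boxes. In that case every point there that reaches distance $6$ is locally connected to one of two adjacent squares that has been painted blue, and (G1) holds. In the interior of painted squares, (G1) is trivial.

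\paragraph{The condition (G2).}
With $b$ fixed, (G2) involves finitely many connection events. Approximate them, using (F3), by Boolean functions of events inside single unit squares. We may take the same list of events in every square, up to translation. Put all these events in $\cE_0$. If $\eps_0$ is small, the lists of different squares depend on different cells, and the approximations hold with high probability in both models. Independently in each square, couple the two lists optimally and then sample the cells given the lists. All lists near $x$ agree with probability $1-O(\eps_0)$. This proves Lemma~\ref{l:coupling}.

\section{Renormalization}\label{s:ren}

We now prove Theorem~\ref{t:crit}. The layer $\omega$ is the given model. The layer $\omega'$ is percolation with bias $\lambda$ on $n^{-1}L_n\T$, where $L_n\to L$ is chosen so that this lattice contains $\Z^2$. The matrix $L$ ranges over a compact neighbourhood of $L_0$. The layers are coupled periodically as in Lemma~\ref{l:coupling}. All limits $n\to\infty$ are taken along a fixed ultrafilter.

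Let $M\ge10^4$ be an odd integer. The \emph{blocks} of level $k\ge1$ are the unit squares dilated by $M^k$. At level $k$ we use the side of a block as the unit of length, and we take $S$ and the painting to be constant on blocks. The bias then becomes $\lambda_k=\lambda M^{3k/4}$. For a block $x$, let $\sigma_x$ consist of the variables $X_y$ located in $\Lambda_4(x)\setminus\Lambda_2(x)$ and of the connections made by $H(S)\cap\Lambda_3(x)$ between points outside $\Lambda_{5/2}(x)$. Define
$$
d_k=\lim_n\ \max_{S,\ \text{painting}}\ d_{TV}\big(\sigma_x\text{ in }H(S\cup\{x\}),\ \sigma_x\text{ in }H(S\setminus\{x\})\big).
$$
By Lemma~\ref{l:transfer}, $d_1$ is at most $M^2$ times the largest probability that a point is not good. Changing the blocks one at a time also gives
\begin{equation}\label{e:compare}
\big|\Prob[M^k\cC]-\mu_{L,\lambda_k}(\cC)\big|\le CJ^2d_k ,
\end{equation}
where $\Prob$ is the law of $\omega$ and $\cC$ is a connection event made of unit squares in a box of side $J$, whose sets $E$ and $F$ each contain a box of side $20$.

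Below we choose three test quads $Q_1,Q_2,Q_3$, depending only on $L_0$, and put
$$
T_k=\big(\Prob[M^kQ_j\text{ is crossed}]-\mu_{L,\lambda_k}(Q_j)\big)_{j=1,2,3}\in\R^3 .
$$
Finally, let $A(m,w)=(M^{3/4}m,w)$ for $(m,w)\in\R\times\C$. The proof rests on the following recursion.

\begin{proposition}\label{p:step}
There are $C_0\ge1$ and, for $L$ near $L_0$, linear maps $W_L:\R\times\C\to\R^3$ with $\|W_L^{\pm1}\|\le C_0$, such that the following holds. For every $\eps>0$ one can choose $M$ and $\eta,\lambda_0>0$, independently of $\omega$ and $b$, and define vectors $u_k\in\R\times\C$, so that whenever $d_k\le\eta$ and $|\lambda_k|\le\lambda_0$,
\begin{align}
|u_{k+1}-Au_k|&\le\eps d_k,\label{e:r1}\\
d_{k+1}&\le C_0|Au_k|+\eps d_k,\label{e:r2}\\
|T_{k+1}-W_LAu_k|&\le\eps(|Au_k|+d_k).\label{e:r3}
\end{align}
\end{proposition}

\subsection{One step}

\paragraph{Pivotal boxes.}
Consider $\omega'$ with a painting that is constant on the squares of a grid of side $\ell$. Call a box of radius $O(r)$ \emph{pivotal} if two distinct blue clusters of the surrounding annulus join it to distance $\ell/4$. Cover the boundary of a free grid square by boxes of this size, spaced $r$ apart. We claim that
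\begin{equation}\label{e:piv}
\sum_{\text{boxes}}\Prob[\text{the box is pivotal}]\le C(r/\ell)^{0.1}.
\end{equation}
Indeed, let the box be at distance about $jr$ from the nearest corner. From radius $r$ to $jr$ we need four alternating arms, or three in a half-plane. From $jr$ to $\ell$, around the corner, we need an arm of some colour in a free square: either one of the two clusters avoids the painted squares, or two diagonal blue squares are left unconnected across a free one. By (F1), the probability is at most $Cj^{-1.24}(jr/\ell)^{0.1}$, and this sums to (\ref{e:piv}).

\paragraph{Localization.}
Work at level $k$. Let $F$ be a bounded function of connections and variables $X_y$ located outside $\Lambda_4(x)$. It is then a function of $\sigma_x$ and of the variables outside $\Lambda_4(x)$, which are independent of $\sigma_x$. Let $\Delta_xF$ be the change in $\E[F]$ when the block $x$ is added to $S$. Clearly $|\Delta_xF|\le Cd_k$.

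Suppose that $F$ is of the same kind with respect to a block $y$ with $|x-y|\ge9$. Then $\sigma_x$ and $\sigma_y$ are independent, and the status of either block has no effect on the law of the other's variable. So removing $y$ from $S$ changes $\Delta_xF$ by at most $Cd_k^2$.

We may also set the bias to zero in a free block $y$ at distance at least $10$ from $S\cup\{x\}$. By Russo's formula, (F1) and (\ref{e:piv}), this changes the law of $\sigma_y$ by at most $C|\lambda_k|$. It therefore changes $\Delta_xF$ by at most $Cd_k|\lambda_k|$.

We will add $O(M^2)$ blocks $x$ in lexicographic order. To \emph{localize} $\Delta_xF$ in a region is to remove from $S$ the blocks of that region outside $\Lambda_9(x)$, and then to set the bias to zero in its blocks outside $\Lambda_{20}(x)$. Our regions have diameter $O(M)$, so the total error due to localization is at most
\begin{equation}\label{e:loc}
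C(M)\,d_k(d_k+|\lambda_k|).
\end{equation}
Since $\eta$ and $\lambda_0$ are chosen after $M$, this is negligible in (\ref{e:r1})--(\ref{e:r3}). If $x$ is at distance more than $10$ from the boundary of the set being filled, localization leaves around it the same \emph{standard pattern}: the blocks within distance $9$ that precede $x$.

\paragraph{Charges.}
Consider two unpainted hybrids in which $S$ and the bias are confined to a bounded set. Apply $L_n^{-1}$, so that Theorem~\ref{t:exp} is available. Each hybrid induces a random wiring of a large disc, independent of the hexagons outside it. Hence there is $u=(m,w)$, the \emph{charge} of the pair, such that the difference of their crossing probabilities of $RQ$ is, in the limit $n\to\infty$,
$$
\langle u,\beta(RQ)\rangle+O(R^{-11/5})\qquad(R\to\infty)
$$
for all squares $Q$ centred at $0$, of any orientation. This property determines $u$, so charges are additive. They are invariant under translations by blocks, since a translation changes $\beta(RQ)$ by $O(R^{-9/4})$. Multiplying the unit of length by $M$ turns $(m,w)$ into $(M^{-5/4}m,M^{-2}w)$. Finally, $u$ is a difference of expectations of a bounded observable, namely a rescaling of $\alpha(\zeta)$. So localization applies to charges.

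Let $u_k$ be the charge created at level $k$ by adding $x$ to the standard pattern, with the bias confined to the blocks within distance $20$ of $x$. Then $|u_k|\le Cd_k$.

\paragraph{Proof of (\ref{e:r1}).}
The charge $u_{k+1}$ is created by adding $M^2$ blocks of level $k$. After localization, all but $O(M)$ of them have charge $u_k$, and the others have charge $O(d_k)$. The sum is $M^2u_k+O(Md_k)$. In the units of level $k+1$, this is $Au_k+O(M^{-1/4}d_k)$.

\paragraph{Proof of (\ref{e:r2}).}
Let $F$ be a $[0,1]$-valued function of the variable $\sigma_0$ of level $k+1$. In the units of level $k$, we add the blocks $x$ of $\Lambda_{M/2}(0)$ and localize in $\Lambda_{3M/2}(0)$. Let $r$ be one plus the distance from $x$ to the grid of level $k+1$. By Lemma~\ref{l:transfer}, $\Delta_xF=0$ unless $x$ is free or adjacent to a free block.

If $r$ is larger than a constant, condition on everything outside $\Lambda_{r/2}(x)$. Then $F$ depends on the inside only if this box is pivotal. In that case we apply Theorem~\ref{t:exp}, with a wiring of a disc of bounded radius containing $\Lambda_{25}(x)$, and with $R\asymp r$. The two laws of the wiring are at distance at most $d_k$, so
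$$
|\Delta_xF|\le C\,\Prob[\Lambda_{Cr}(x)\text{ is pivotal}]\,\big(|m_k|r^{-5/4}+|w_k|r^{-2}+d_kr^{-11/5}\big),
$$
where $u_k=(m_k,w_k)$. For bounded $r$, the same inequality follows from the definition of $d_k$. By (\ref{e:piv}), the blocks with $r$ in a given dyadic range contribute at most
\begin{equation}\label{e:dyadic}
C(r/M)^{0.1}\big(|m_k|r^{3/4}+|w_k|+d_kr^{-1/5}\big).
\end{equation}
The sum over dyadic $r\le M$ is at most $C|Au_k|+CM^{-0.1}d_k$, with $C$ independent of $M$. This is where we need the exponent $11/5$ to exceed $2$.

\paragraph{The test quads.}
Let $\Phi$ map a quad $Q$ conformally onto $(0,\mathfrak m)\times(0,1)$, sending the marked arcs to the vertical sides. Write $\beta(Q,z)=\beta(Q-z)$. We claim that
\begin{equation}\label{e:stress}
\beta_1(Q,z)=c(\mathfrak m)\,\Phi'(z)^2,
\end{equation}
with $c$ real, continuous and nowhere zero. To see this, put $z_j=e^{i\vt_j}$ and $s_{ij}=\sin((\vt_j-\vt_i)/2)$. The quadratic differential $(z_1-z_3)(z_2-z_4)\,dz^2/\prod_j(z-z_j)$ is M\"obius invariant, and is a real multiple of $d\Phi^2$ by the Schwarz--Christoffel formula. Its value at $0$ is $-4s_{13}s_{24}\phi(\vt)$. Since $\psi/(s_{13}s_{24})$ is a function of the cross-ratio, (\ref{e:stress}) follows.

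Choose quads $Q_j$, $j=1,2,3$, made of unit squares, such that $L_0^{-1}Q_j$ is close after rescaling to a square rotated by $j\pi/3$. Attach sets $E_j$ and $F_j$ along their marked arcs. The integrals $I_j=\int_{L_0^{-1}Q_j}\Phi'^2$ have directions close to the three cube roots of unity, so $0$ is interior to their convex hull. Define
$$
(W_Lu)_j=|\det L|\int_{L^{-1}Q_j}\langle u,\beta(L^{-1}Q_j,z)\rangle\,d^2z .
$$
If $W_{L_0}(m,w)=0$, a positive combination of the three equations eliminates $w$, by (\ref{e:stress}). Since $\beta_0>0$, we get $m=0$, and then $w=0$. Thus $W_L$ is uniformly invertible near $L_0$.

\paragraph{Proof of (\ref{e:r3}).}
Paint according to $Q_j$ at level $k+1$, and let $F$ indicate that the centres of two blocks of that level, one in $E_j$ and one in $F_j$, are connected. Starting from $S=\emptyset$, add the blocks of level $k$ that are free or adjacent to a free block. The sum of the $\Delta_xF$ is the $j$th coordinate of $T_{k+1}$. Localize, and fix a small $\kappa>0$. By (\ref{e:dyadic}), the blocks with $r\le\kappa M$ contribute $O(\kappa^{0.1}|Au_k|+M^{-0.1}d_k)$. For the others, the last assertion of Theorem~\ref{t:exp} gives
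$$
\Delta_xF=M^{-2}\big\langle Au_k,\beta(L^{-1}Q_j,L^{-1}x/M)\big\rangle+O\big((\kappa M)^{-11/5}d_k\big).
$$
The main terms form a Riemann sum for $(W_LAu_k)_j$. Taking $\kappa$ small, then $M$ large, and then $\eta$ and $\lambda_0$ small in (\ref{e:loc}) completes the proof of Proposition~\ref{p:step}.

\subsection{Choice of the reference lattice}

Fix $\eps$ small in terms of $C_0$, take $M,\eta,\lambda_0$ from Proposition~\ref{p:step}, and put $\tau_0=\eta/(4C_0^2)$. Extend $T_k$ to real $t\ge2$ by linear interpolation.

\begin{lemma}\label{l:apriori}
Let $K\ge2$. Suppose that $d_1\le\eta$, that $|\lambda_K|\le\lambda_0$, and that $|T_k|\le\tau_0$ for $2\le k\le K$. Then
\begin{equation}\label{e:dT}
d_k\le2C_0^2|T_k|+d_{k-1}/8\le\eta\qquad(2\le k\le K).
\end{equation}
If moreover $T_t=0$ for some $t\in[K,K+1)$, then
\begin{equation}\label{e:decay}
d_k\le4^{1-k}\eta,\qquad|T_k|\le4^{2-k}\eta\qquad(2\le k\le K).
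\end{equation}
\end{lemma}

Indeed, (\ref{e:r3}) gives $|Au_{k-1}|\le2C_0|T_k|+2C_0\eps d_{k-1}$. Inserting this in (\ref{e:r2}) gives (\ref{e:dT}) by induction. In particular, Proposition~\ref{p:step} applies for all $k\le K$.

Now let $T_{K+s}=0$ with $0\le s<1$, and let $C$ denote constants that depend only on $C_0$. By (\ref{e:r1}) and (\ref{e:r3}),
$$
|(1-s)u_K+sAu_K|\le C\eps\big((1-s)|u_K|+s|Au_K|+d_{K-1}+d_K\big).
$$
Since $A$ is diagonal and positive, the left side is at least half of $(1-s)|u_K|+s|Au_K|$, and $|Au_K|\ge|u_K|$. Hence $|u_K|\le C\eps(d_{K-1}+d_K)$. With (\ref{e:r1}) and (\ref{e:r2}), this gives $|Au_{K-1}|\le C\eps d_{K-1}$. So the inequality
$$
|Au_k|\le d_k/(8C_0)
$$
holds for $k=K-1$. If it holds for some $k\ge2$, then
$$
|Au_{k-1}|\le|u_k|+\eps d_{k-1}\le|Au_{k-1}|/8+2\eps d_{k-1},
$$
and so it holds for $k-1$. Therefore, for all $k<K$, (\ref{e:r2}) gives $d_{k+1}\le d_k/4$ and (\ref{e:r3}) gives $|T_{k+1}|\le d_k$. This proves (\ref{e:decay}).

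\paragraph{A degree computation.}
For small $a\in\C$, define $L_a$ by $L_a^{-1}z=L_0^{-1}z+a\,\overline{L_0^{-1}z}$. Consider the map
$$
\Gamma(\lambda,a)=\big(\mu_{L_a,\lambda}(Q_j)-\mu_{L_0,0}(Q_j)\big)_{j=1,2,3}.
$$
By the classical variational formula, the extremal length of $L_a^{-1}Q_j$ is $\mathfrak m_j+2\Re(aI_j)+o(|a|)$. Cardy's formula then gives $\Gamma_j(0,a)=-c_j\Re(aI_j)+o(|a|)$, with $c_j>0$. For small $a\ne0$, this vector has coordinates of both signs, of order $|a|$. By (F2), all coordinates of $\Gamma(\lambda,a)-\Gamma(0,a)$ have the sign of $\lambda$. Hence the linear homotopy from $\Gamma$ to the invertible linear map $(\lambda-c_j\Re(aI_j))_j$ has no zero near the origin other than the origin itself.

Choose $\tau>0$, and decrease $\lambda_0$, so that on the box $\mathcal B=\{|\lambda|\le\lambda_0,\ |a|\le\tau\}$:
\begin{itemize}
\item $\Gamma$ has degree $\pm1$, $|\Gamma|\le\tau_0/2$, and $|\Gamma|\ge2c_*$ on $\partial\mathcal B$ for some $c_*>0$;
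\item for large $n$, the layer $\omega'$ with parameters $(L_a,\lambda)$ satisfies the hypothesis of Lemma~\ref{l:coupling}, applied to $\mu_{L_0,0}$ and to $\eta/M^2$.
\end{itemize}
Take $k_0$ so large that $4^{2-k_0}\eta<c_*$; one further condition on $k_0$ appears below. Let $\cE$ consist of $\cE_0$ and of the crossings of the quads $M^kQ_j$ for $k\le k_0$. Take $\eps_*<\min(\eps_0,c_*/2)$, and let $\omega$ be $(\cE,\eps_*)$-close to $\mu_{L_0,0}$.

Then $d_1\le\eta$ on $\mathcal B$. The function $T_t(\lambda,a)$ is continuous by (F2), and $|T_k+\Gamma(\lambda_k,a)|<c_*$ for $k\le k_0$. Consider the set
$$
\mathcal U=\big\{(\lambda,a,t):\ t\ge k_0,\ |\lambda|M^{3t/4}<\lambda_0,\ |a|<\tau,\ |T_s|<\tau_0\text{ for all }s\in[2,t]\big\},
$$
which is open in $\R\times\C\times[k_0,\infty)$. Its slice at $t=k_0$ is the interior of $\mathcal B$, in the variables $(\lambda_{k_0},a)$. On this slice, $T_{k_0}$ has degree $\pm1$.

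Lemma~\ref{l:apriori} applies to any zero of $T_t$ in the closure of $\mathcal U$. It shows that $|T_s|<c_*$ for $k_0\le s\le t$. Hence $|T_s|<\tau_0$ on $[2,t]$, and $|a|<\tau$ because $|T_{k_0}|<c_*$. So a zero can lie on the boundary of $\mathcal U$ only if $|\lambda|M^{3t/4}=\lambda_0$. This leaves two cases.

\paragraph{No zero on the boundary.}
By the homotopy invariance of the degree, every slice of $\mathcal U$ contains a zero. Take a limit point of these zeros as $t\to\infty$. It has $\lambda=0$, and by continuity $|T_k|\le\min(\tau_0,4^{2-k}\eta)$ there for all $k\ge2$. By (\ref{e:dT}), $d_k\to0$ for this choice of $L=L_a$.

Given a quad $Q$ and a large $\ell$, choose $k$ with $M^j\le\ell/M^k<M^{j+1}$. Squeeze the crossing of $\ell Q$ between two connection events made of blocks of level $k$, and apply (\ref{e:compare}). Letting $\ell\to\infty$ and then $j\to\infty$ gives the limit $\mu_{L,0}(Q)$. Annuli and squares with a painted centre are treated in the same way. This is alternative (a).

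\paragraph{A zero on the boundary.}
Let $K=\lfloor t\rfloor\ge k_0$. Then $\lambda_0M^{-3/4}\le|\lambda_K|\le\lambda_0$, and $d_k\le4^{1-k_0}\eta$ for $k_0\le k\le K$. By (F2), there is $J\ge M$, depending only on $L_0,\lambda_0,M$, with the following property. Under $\mu_{L_a,\lambda_K}$, the colour favoured by the bias crosses $J\times3J$ rectangles with probability so high that the usual Peierls argument, with room to spare, gives exponential decay for the other colour. For $k\le K$, and rectangles of size between $1$ and $J$, the $\mu_{L_a,\lambda_k}$-crossing probabilities of both colours are bounded below.

The last condition on $k_0$ is that $J^24^{-k_0}$ be small enough for (\ref{e:compare}) to transfer these estimates to $\omega$. We obtain alternative (b), with $n_0=10M^{k_0}$ and $n_*=JM^K$. This completes the proof of Theorem~\ref{t:crit}.

\section{Random periodic weights}\label{s:typ}

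It remains to prove Proposition~\ref{p:typ}. Fix $\lambda$, and define $p=p(\lambda)$ by
$$
p\bar h=\bar p:=\frac12+\frac{\lambda}{N^2\pi_4^\T(N)} .
$$
We show that the law under $\Prob_{p(\lambda)}$ of any finite family of connection events converges in probability to $\mu_{L_0,\lambda}$.

\paragraph{Events within a period.}
Let $F$ be a Boolean function of connection events located in a box of side $1/2$. The weights in this box are independent. After averaging over them, the colouring of the box is exactly percolation on $N^{-1}L_0\T$ with bias $\lambda$. In terms of the Fourier expansion of $F$ for this measure,
$$
\operatorname{Var}_h\big(\E_p[F]\big)=\sum_{V\ne\emptyset}\gamma^{|V|}\widehat F(V)^2,\qquad
\gamma=\frac{\operatorname{Var}(ph_v)}{\bar p(1-\bar p)}\le\frac{p-\bar p}{1-\bar p}.
$$
Since $p\to1/(2\bar h)<1$, the number $\gamma$ stays away from $1$. By (F1) and (\ref{e:piv}), the sum of the squared influences of $F$ is at most
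$$
C\sum_{r\le N\text{ dyadic}}r^{2-2.48}\,(r/N)^{0.1},
$$
which tends to $0$. The variance therefore tends to $0$, by the theorem of Benjamini, Kalai and Schramm \cite{BKS} in its version for biased measures \cite{KK}.

\paragraph{Larger events.}
Given a finite family of connection events, choose a grid of side $1/K$, with $K>2000$, on which all of them are drawn and which is fine enough for the interpolation of Section~\ref{s:coup}. Take its squares as unit squares, and take $\omega'$ to be the triangular lattice with bias $\lambda$. The events $\cE_0+x$ of Lemma~\ref{l:coupling} then lie in boxes of side $1/2$, and up to periodicity there are only $K^2$ values of $x$. So for any $\eta>0$, the lemma applies with probability tending to one. By Lemma~\ref{l:transfer}, the given events agree in the two layers outside a set of probability $O(K^2\eta)$. This proves the convergence.

\paragraph{The threshold.}
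Fix a small $\lambda>0$. By (F2), long rectangles of some large fixed size are crossed with probability close to one by blue paths at $p(\lambda/2)$, and by yellow paths at $p(-\lambda/2)$. The Peierls argument gives $p(-\lambda)<p_c<p(\lambda)$, with probability tending to one. For $p$ in this interval, the monotone coupling shows that the law of $\cE$ under $\Prob_p$ differs from its law under $\Prob_{p(0)}$ by at most
$$
\sum_{\cC\in\cE}\big(\Prob_{p(\lambda)}[\cC]-\Prob_{p(-\lambda)}[\cC]\big).
$$
The limit of this sum as $N\to\infty$ is less than $\eps/2$ if $\lambda$ is small. This proves Proposition~\ref{p:typ}, and hence Theorem~\ref{t:main}.

\section{Some open questions}

\begin{enumerate}
\item Verify the hypothesis of Theorem~\ref{t:crit} for site percolation on $\Z^2$. A version with explicit constants would turn this into a finite computation. A conceptual proof would have to explain why the two colours become symmetric at large scales.

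\item Prove the analogue of Theorem~\ref{t:main} for bond percolation on the universal cover of a uniformly chosen map on the torus with $N$ edges.

\item Extend Theorem~\ref{t:crit} to two-dimensional graphs that are not planar, such as slabs. Theorem~\ref{t:exp} already allows non-planar wirings, but our proof of (G1) uses planarity.

\item Find the order of magnitude and the limiting laws of $p_c-1/(2\bar h)$ and of the distortion $L$ in Theorem~\ref{t:main}.
\end{enumerate}

\end{document}
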